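\documentclass[10pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[skip=0.45\baselineskip plus 2pt,indent=0pt]{parskip}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\covrad}{\operatorname{covrad}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}

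\title{\Large\bfseries Explicit Lattices That Almost Cover Space\\ as Well as Random Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Place a ball of volume $\theta\det\Lambda$ at every point of a lattice $\Lambda\subseteq\R^n$.
Rogers and Schmidt showed that a random lattice leaves, on average, a proportion $e^{-\theta}+o(1)$ of space uncovered.
We give a deterministic polynomial-time construction of lattices that leave at most $e^{-\theta}+o(1)$ uncovered, for every $\theta$.
These lattices attain Zador's random quantization bound up to a factor $1+o(1/n)$, and their error probability under Gaussian noise is within $O(n^{-1/2})$ of the best possible.
They also give explicit exact lattice coverings of density $\exp(O(\sqrt n\log n))$.
The same method yields explicit binary linear codes whose dimension, at any fixed error probability on a binary symmetric channel, is optimal up to an additive constant.

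The construction glues blocks of logarithmic dimension by a Reed--Solomon code.
Each block carries two nested lattices, one slightly too dense and one slightly too sparse.
After a negligible part of the ball is removed, the second moment of the covering multiplicity is asymptotically no larger than for a Poisson process.
\end{abstract}

\section{Introduction}

\subsection{Lattice coverings and the construction problem}

Write $B_R$ for the closed Euclidean ball of radius $R$ about the origin, $\kappa_n$ for the volume of the unit ball in $\R^n$, and $|S|$ for the measure of a set $S$.
For a full-rank lattice $\Lambda\subseteq\R^n$ and $\theta>0$, define $R(\theta)$ by $\kappa_nR(\theta)^n=\theta\det\Lambda$.
For $y$ uniform on $\R^n/\Lambda$, put
\[
  N_\theta\coloneqq\#\bigl((y-\Lambda)\cap B_{R(\theta)}\bigr)
  \quad\text{and}\quad
  u_\Lambda(\theta)\coloneqq\Prb[N_\theta=0].
\]
Thus $u_\Lambda(\theta)$ is the proportion of space missed by the balls at density $\theta$.
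If $\cV$ is the Voronoi cell of $\Lambda$, then
\begin{equation}\label{eq:voronoi}
  1-u_\Lambda(\theta)=\frac{|\cV\cap B_{R(\theta)}|}{\det\Lambda}\le\min\{1,\theta\}.
\end{equation}
The \emph{covering density} of $\Lambda$ is the least $\theta$ with $u_\Lambda(\theta)=0$.

Efficient lattices in high dimensions are usually shown to exist by averaging, and it is an old problem to exhibit them; see Conway and Sloane~\cite[Chapters~1--3]{CS}.
We call a sequence $\Lambda_n\subseteq\R^n$ \emph{explicit} if a deterministic algorithm outputs a rational basis of $\Lambda_n$ in time polynomial in $n$.
Logarithms without a base are natural, and asymptotic notation refers to $n\to\infty$.

\subsection{Previous bounds}

The existence problem for general convex bodies is now well understood.
Improving on Rogers~\cite{Rogers1959}, Ordentlich, Regev, and Weiss~\cite{ORW} proved that every convex body has a lattice covering of density $O(n^2)$.
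Li and Liu~\cite{LiLiu} reduced this to $n\log n\,(\log\log n)^{10/3+o(1)}$ and found bodies that require $cn\log n$.
Two subsequent preprints of OpenAI~\cite{OpenAI} announce the upper bound $O(n\log n)$ and a matching lower bound for arbitrary translative coverings.
For the ball, Coxeter, Few, and Rogers~\cite{CFR} proved a lower bound of order $n$.

The upper bounds in~\cite{Rogers1959,ORW,LiLiu} all begin with a lattice that covers most of space, and then remove its holes.
That initial lattice comes from the mean-hole estimate of Rogers~\cite{Rogers1958} and Schmidt~\cite{Schmidt}: the Haar average of $u_\Lambda(\theta)$ is $e^{-\theta}+o(1)$.
The function $u_\Lambda$ also governs quantization and coding.
Ordentlich~\cite{Ordentlich} used an averaged bound of the form $1/(1+\theta)$ to show that random lattices and random linear codes are nearly ideal for both tasks.
The benchmarks in these subjects, due to Zador~\cite{Zador}, to Ingber, Zamir, and Feder~\cite{IZF}, and to Polyanskiy, Poor, and Verd\'u~\cite{PPV}, were likewise attained by random choice.

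Explicit constructions have been much weaker.
The coverings of Davenport~\cite{Davenport} and Watson~\cite{Watson} have exponential density.
A direct sum of blocks small enough for exhaustive search loses a factor in every block, and gives density $\exp(n^{1-o(1)})$.
Polar lattices are optimal to first order for Gaussian coding and for quantization~\cite{LYLW,LLLB}.
For binary channels, Guruswami, Riazanov, and Ye~\cite{GRY} construct efficiently decodable codes whose dimension is within $n^{1/2+\alpha}$ of the optimum, for every $\alpha>0$.
In the language of densities, such a loss is a factor $\exp(n^{1/2+\alpha})$.
We know of no earlier explicit lattices for which balls of polynomial density were proved to cover a fixed positive proportion of space.

\subsection{Main results}

Our main theorem is a deterministic counterpart of the mean-hole estimate for balls.

\begin{theorem}\label{thm:main}
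There is an explicit sequence of lattices $\Lambda_n\subseteq\R^n$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all sufficiently large $n$ and every $\theta>0$,
\[
  1-u_{\Lambda_n}(\theta)\ge(1-n^{-2})\frac{\theta}{1+\theta}.
\]
\item For every fixed $\theta>0$, one has $u_{\Lambda_n}(\theta)\le e^{-\theta}+o(1)$.
\end{enumerate}
\end{theorem}

In particular, the Voronoi cell of $\Lambda_n$ shares at least $1-1/e-o(1)$ of its volume with the ball of the same volume.

Let $G(\Lambda)\coloneqq\E\dist(y,\Lambda)^2/\bigl(n(\det\Lambda)^{2/n}\bigr)$ be the normalized second moment, and let $\gamma_\sigma$ be the centered Gaussian measure with covariance $\sigma^2I_n$.

\begin{theorem}\label{thm:quant}
The lattices of Theorem~\ref{thm:main} satisfy
\[
  G(\Lambda_n)\le\bigl(1+o(1/n)\bigr)\frac{\Gamma(1+2/n)}{n\kappa_n^{2/n}}.
\]
Moreover, their Voronoi cells satisfy $\gamma_\sigma(\cV)\ge\gamma_\sigma(B_{R(1)})-O(n^{-1/2})$, uniformly in $\sigma>0$.
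\end{theorem}

The fraction in the display is Zador's bound for random, non-lattice quantizers.
It exceeds the universal lower bound $1/((n+2)\kappa_n^{2/n})$ by a factor $1+O(1/n)$.
The number $\gamma_\sigma(\cV)$ is the probability of correct decoding under Gaussian noise, and it is at most $\gamma_\sigma(B_{R(1)})$ for every lattice of the same determinant.

Inserting these lattices into Davenport's gluing construction gives exact coverings.

\begin{theorem}\label{thm:exact}
There is an explicit sequence of lattices in $\R^n$ with covering density $\exp(O(\sqrt n\log n))$.
\end{theorem}

The method also works in Hamming space.
Let $H$ be the binary entropy function, in bits.

\begin{theorem}\label{thm:codes}
Fix $0<p<1/2$.
Given a sufficiently large $n$ and an integer $m$ with $|m-nH(p)|\le n^{2/3}$, one can construct in deterministic polynomial time a binary linear code of length $n$ and dimension $n-m$ with the following properties.
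\begin{enumerate}[label=\textup{(\roman*)}]
\item If $t$ is an integer with $|t-pn|\le n^{2/3}$ and $\theta_t\coloneqq2^{-m}\sum_{i\le t}\binom ni$, then the Hamming balls of radius $t$ about the codewords cover a proportion at least $(1-n^{-2})\theta_t/(1+\theta_t)$ of $\F_2^n$.
\item On the binary symmetric channel with crossover probability $p$, the maximum-likelihood error probability is within $O_p(n^{-1/2})$ of the minimum over all codes of the same length and size.
\end{enumerate}
In particular, any fixed error probability $\delta\in(0,1)$ is achieved by explicit codes of dimension
\begin{equation}\label{eq:ppv}
  n(1-H(p))-\sqrt{np(1-p)}\,\log_2\frac{1-p}{p}\;\Phi^{-1}(1-\delta)+\frac12\log_2n-O_{p,\delta}(1),
\end{equation}
where $\Phi$ is the standard normal distribution function.
\end{theorem}

By~\cite{PPV}, no code improves on \eqref{eq:ppv} by more than a constant.

\begin{remark}
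Theorems~\ref{thm:main}, \ref{thm:quant}, and~\ref{thm:codes} match the random constructions, but Theorem~\ref{thm:exact} does not: we do not obtain explicit exact coverings of polynomial density.
We also do not narrow the gap between $n$ and $n\log n$ for the optimal covering density of the ball.
The running times are polynomials of very large degree, and no efficient decoding algorithm is claimed.
\end{remark}

\subsection{Ideas behind the construction}

Split the coordinates into blocks of dimension about $C\log n$.
In each block, take two nested lattices whose quotient is $\F_Q$, where $Q$ is a fixed power of $n$.
We make the finer lattice too dense by a factor $\sqrt Q$, so that the coarser one is too sparse by the same factor.
A vector belongs to $\Lambda_n$ if every block lies in the finer lattice and the resulting labels in $\F_Q$ form a word of a Reed--Solomon code of rate about $1/2$.
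This is a generalized concatenation in the tradition of Forney~\cite{Forney} and of Blokh and Zyablov~\cite{BZ}.
Thommesen~\cite{Thommesen} showed that concatenation can match random coding when the inner codes are independently random.
Here the inner lattices are fixed.

The second moment of the multiplicity is a sum of intersection volumes over lattice vectors.
We choose each block so that its nonzero vectors contribute almost equally to all $Q$ labels.
The only irregular contribution then comes from the zero vector.
Consequently, the outer code enters only through the number of its words that vanish on a given set, and this number is known exactly.
The excess density of the finer lattice controls vectors with few zero blocks, and the sparsity of the coarser lattice controls vectors with many.
Both estimates require every block of a point to have nearly typical length, so we first discard the small part of the ball where this fails.

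The second moment gives the bound $1/(1+\theta)$.
To reach $e^{-\theta}$, we move the target by a small Gaussian vector, which preserves its distribution and selects a random subset of the nearby lattice points.
This use of invariance is modeled on the study of competing particle systems by Ruzmaikina and Aizenman~\cite{RA} and by Arguin and Aizenman~\cite{AA}.

\subsection{Organization}

Section~\ref{sec:tools} collects the external results and two algorithmic lemmas.
Section~\ref{sec:concat} proves the concatenation estimate.
Section~\ref{sec:blocks} constructs the Euclidean blocks, and Section~\ref{sec:lattice} assembles them.
Section~\ref{sec:exp} derives the exponential bound.
The lattice theorems are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:codes} in Section~\ref{sec:codes}.

\section{Tools for the construction}\label{sec:tools}

Let $\mathbb G$ be $\R^d$ with Lebesgue measure or $\F_2^d$ with counting measure.
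A lattice in $\F_2^d$ means a linear subspace, and its determinant is its index.
For a lattice $\Lambda\subseteq\mathbb G$, a bounded measurable set $U$, and $y$ uniform on $\mathbb G/\Lambda$, let $N_U\coloneqq\#((y-\Lambda)\cap U)$.
Unfolding gives
\begin{equation}\label{eq:unfold}
  \E N_U=\frac{|U|}{\det\Lambda}
  \quad\text{and}\quad
  \E N_U^2=\frac1{\det\Lambda}\sum_{\lambda\in\Lambda}|U\cap(U+\lambda)|.
\end{equation}
For a Euclidean lattice $L$, write $\lambda_1(L)$ for its minimum distance, $\covrad(L)$ for its covering radius, and $L^*$ for its dual.

We use three external results.

\begin{theorem}[Micciancio--Voulgaris~\cite{MV}; Dadush--Peikert--Vempala~\cite{DPV}]\label{thm:MV}
For a rational lattice in $\R^d$, a closest lattice vector to a rational point can be found deterministically in time $2^{O(d)}$.
The $N$ lattice points in a given ball can be listed deterministically in time $2^{O(d)}(N+1)$.
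Both bounds omit a polynomial factor in the input length.
\end{theorem}

\begin{theorem}[Landau~\cite{Landau}]\label{thm:Landau}
The Bessel functions satisfy $|J_\nu(x)|\le x^{-1/3}$ for all $\nu>0$ and $x>0$.
\end{theorem}

\begin{theorem}[Slepian~\cite{Slepian}]\label{thm:Slepian}
Let $(\xi_i)$ and $(\xi_i')$ be centered Gaussian vectors with unit variances and $\E\xi_i\xi_j\le\E\xi_i'\xi_j'$ for all $i,j$.
Then $\Prb[\xi_i\le a_i\text{ for all }i]\le\Prb[\xi_i'\le a_i\text{ for all }i]$ for all real $a_i$.
\end{theorem}

The first lemma is the greedy construction of Rogers~\cite{Rogers1950}, whose algorithmic use goes back to Micciancio~\cite{Micciancio}.

\begin{lemma}\label{lem:greedy}
In deterministic time $2^{O(d)}$, one can construct a rational lattice $M\subseteq\R^d$ with $\lambda_1(M)=1$ and $\covrad(M)\le3/2$.
\end{lemma}

\begin{proof}
Start with $M=\Z^d$.
While some $v\in\frac13M$ has $\dist(v,M)\ge1$, replace $M$ by $M\cup(M+v)\cup(M-v)$.
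This preserves the minimum distance and divides the determinant by $3$.
Since $\det M\ge2^{-d}\kappa_d$, there are $O(d\log d)$ steps, and each uses $3^d$ closest-vector computations.
At termination, $\covrad(M)\le\frac13\covrad(M)+1$.
\end{proof}

The second lemma is an application of the method of conditional expectations.

\begin{lemma}\label{lem:hash}
Let $q$ be prime, let $1\le a\le d-2$, and let $X\subseteq\F_q^d\setminus\{0\}$ and $Y\subseteq\F_q^a$ be nonempty.
Let $w_1,\ldots,w_m$ be nonnegative rational functions on $X$.
In deterministic time polynomial in $q^a$ and the input length, one can find a surjective linear map $h\colon\F_q^d\to\F_q^a$ such that, for all $i$ and all $\alpha\in Y$,
\[
  \sum_{x\colon h(x)=\alpha}w_i(x)
  \le q^{-a}\sum_xw_i(x)+\Bigl(2m\,\#Y\,q^{1-a}\sum_xw_i(x)^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that no $w_i$ vanishes identically.
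Choose $h$ uniformly among all linear maps.
Let $Z_{i,\alpha}$ be the left side minus its mean $q^{-a}\sum_xw_i(x)$.
The values $h(x)$ and $h(x')$ are independent unless $x$ and $x'$ are proportional.
Hence
\[
  \E Z_{i,\alpha}^2\le q^{-a}\sum_{x\parallel x'}w_i(x)w_i(x')\le q^{1-a}\sum_xw_i(x)^2\eqqcolon v_i.
\]
The random variable
\[
  \Psi(h)\coloneqq\sum_{i,\alpha}\frac{Z_{i,\alpha}^2}{2m\,\#Y\,v_i}+\#\{z\in\F_q^a\setminus\{0\}\colon z^{\mathsf T}h=0\}
\]
therefore has mean at most $1/2+q^{a-d}<1$.
Every $h$ with $\Psi(h)<1$ has the required properties.

After the squares are expanded, $\Psi$ is a linear combination of polynomially many indicators of linear systems in the entries of $h$.
Its conditional expectation given any set of entries is computable by Gaussian elimination.
Fix the entries one at a time without increasing this expectation.
\end{proof}

\section{The concatenation estimate}\label{sec:concat}

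We first isolate the properties needed from a single block.
Let $Q$ be a prime power.
A \emph{$Q$-regular block} in $\mathbb G$ consists of a lattice $\Delta\subseteq\mathbb G$ of determinant $D$, a surjective additive homomorphism $\chi\colon\Delta\to\F_Q$, and disjoint bounded measurable sets $S_1,\ldots,S_\nu$, called \emph{shells}, such that
\begin{equation}\label{eq:window}
  \nu\le Q^{1/8}
  \quad\text{and}\quad
  Q^{1/4}\le\frac{|S_s|}{D}\le Q^{3/4}\quad\text{for all }s,
\end{equation}
and such that, for all $s,t$ and all $\alpha\in\F_Q$,
\begin{equation}\label{eq:regular}
  \sum_{\substack{\lambda\in\Delta\setminus\{0\}\\ \chi(\lambda)=\alpha}}|S_s\cap(S_t+\lambda)|
  \le(1+Q^{-1/4})\frac{|S_s||S_t|}{QD}.
\end{equation}

Let $1\le k\le r\le Q$.
Let $\cC\subseteq\F_Q^r$ be the Reed--Solomon code obtained by evaluating the polynomials of degree less than $k$ at $r$ distinct points.
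For every $J\subseteq\{1,\ldots,r\}$, exactly $Q^{\max\{k-\#J,0\}}$ words of $\cC$ vanish on $J$.

Given $r$ blocks, with data $\Delta_i$, $D_i$, $\chi_i$, and $S_{i,s}$, define their \emph{concatenation} by
\[
  \Lambda\coloneqq\Bigl\{(\lambda_1,\ldots,\lambda_r)\in\prod_i\Delta_i\colon(\chi_1(\lambda_1),\ldots,\chi_r(\lambda_r))\in\cC\Bigr\}.
\]
Its determinant is
\begin{equation}\label{eq:det}
  \det\Lambda=Q^{r-k}\prod_iD_i.
\end{equation}
A \emph{cell} is a product $S_{\mathbf s}\coloneqq\prod_iS_{i,s_i}$ of one shell from each block.

The next proposition is the central estimate of the paper.
For comparison, a Poisson variable of mean $\theta$ has second moment $\theta+\theta^2$.

\begin{proposition}\label{prop:concat}
Suppose that all $r$ blocks are $Q$-regular.
Let $U$ be any union of cells, and put $\theta\coloneqq|U|/\det\Lambda$.
Then
\[
  \E N_U^2\le\exp(2rQ^{-1/8})\,(\theta+\theta^2).
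\]
\end{proposition}

\begin{proof}
We expand \eqref{eq:unfold} according to the blocks in which the lattice vector is zero, and then distinguish whether there are more than $k$ of them.

Fix cells $S_{\mathbf s},S_{\mathbf t}\subseteq U$.
Put $\eta\coloneqq Q^{-1/4}$ and $m_i\coloneqq|S_{i,t_i}|/D_i$.
The shells of a block are disjoint, so restoring the zero vector in \eqref{eq:regular} gives
\[
  \sum_{\lambda_i\colon\chi_i(\lambda_i)=\alpha}|S_{i,s_i}\cap(S_{i,t_i}+\lambda_i)|
  \le|S_{i,s_i}|\Bigl(\1_{\{\alpha=0,\ s_i=t_i\}}+(1+\eta)\frac{m_i}Q\Bigr).
\]
Multiply these inequalities over $i$ and sum over the words of $\cC$.
We obtain
\begin{equation}\label{eq:expand}
  \sum_{\lambda\in\Lambda}|S_{\mathbf s}\cap(S_{\mathbf t}+\lambda)|
  \le|S_{\mathbf s}|\sum_{J\subseteq\{i\colon s_i=t_i\}}Q^{\max\{k-\#J,0\}}\prod_{i\notin J}(1+\eta)\frac{m_i}Q.
\end{equation}

\emph{Few zero blocks.}
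Suppose that $\#J\le k$.
The powers of $Q$ in the corresponding summand multiply to $Q^{k-r}$.
By \eqref{eq:det}, $Q^{k-r}\prod_im_i=|S_{\mathbf t}|/\det\Lambda$.
Hence the summand is at most
\[
  (1+\eta)^r\frac{|S_{\mathbf t}|}{\det\Lambda}\prod_{i\in J}\frac1{m_i}
  \le(1+\eta)^r\frac{|S_{\mathbf t}|}{\det\Lambda}\,\eta^{\#J},
\]
where we used the lower bound in \eqref{eq:window}.
After summation over $J$, $\mathbf s$, and $\mathbf t$, these terms contribute at most $(1+\eta)^{2r}|U|^2/\det\Lambda$.

\emph{Many zero blocks.}
Suppose that $\#J>k$.
By the upper bound in \eqref{eq:window}, the summand is at most $(2Q^{-1/4})^{r-\#J}$.
For fixed $\mathbf s$ and $J$, at most $Q^{(r-\#J)/8}$ choices of $\mathbf t$ agree with $\mathbf s$ on $J$.
These terms therefore contribute at most
\[
  |U|\sum_J(2Q^{-1/8})^{r-\#J}\le(1+2Q^{-1/8})^r|U|.
\]

Add the two contributions and divide by $\det\Lambda$.
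\end{proof}

\section{Regular blocks in Euclidean space}\label{sec:blocks}

Set $K\coloneqq2000$ and $\varepsilon\coloneqq1/(10K)$.
Throughout this section, $Q$ is a sufficiently large prime and $d$ is an integer with
\[
  K\log Q\le d\le K\log Q+2.
\]
In particular, $2^{O(d)}=Q^{O(1)}$.
Let $V_d\coloneqq\kappa_dd^{d/2}$, abbreviated to $V$, be the volume of $B_{\sqrt d}\subseteq\R^d$.
Define
\begin{equation}\label{eq:shells}
  \nu\coloneqq\lfloor Q^{1/10}\rfloor,\qquad
  \rho_s\coloneqq\sqrt d\,e^{\varepsilon(2s/\nu-1)},\qquad
  S_s\coloneqq B_{\rho_s}\setminus B_{\rho_{s-1}}\quad(1\le s\le\nu).
\end{equation}
Each shell has volume between $Ve^{-\varepsilon d}\cdot2\varepsilon d/\nu$ and $Ve^{\varepsilon d}$.
Since $e^{\varepsilon d}\le2Q^{1/10}$, it follows that
\begin{equation}\label{eq:shell-volume}
  VQ^{-1/5}\le|S_s|\le VQ^{1/5}.
\end{equation}

\begin{proposition}\label{prop:block}
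In deterministic time $Q^{O(1)}$, one can construct a rational $Q$-regular block in $\R^d$ with the shells \eqref{eq:shells} and with $VQ^{-1/2}\le D\le2VQ^{-1/2}$.
\end{proposition}

We obtain the block as a sublattice of an auxiliary lattice $L$.
This lattice must be dense enough for sums over it to approximate integrals, while having only $Q^{O(1)}$ relevant vectors.

\subsection{An auxiliary lattice}

Put $j\coloneqq7K$, and take $M$ from Lemma~\ref{lem:greedy}.
Let $L$ be a rational multiple of $M^*$ such that
\begin{equation}\label{eq:detL}
  VQ^{-j-1/2}\le\det L\le2VQ^{-j-1/2}.
\end{equation}
Write $\lambda^*\coloneqq\lambda_1(L^*)$, so that $\covrad(L^*)\le3\lambda^*/2$.
The number $(\det L)^{1/d}$ lies between two positive absolute constants, and
$\kappa_d(\lambda^*/2)^d\le1/\det L\le\kappa_d(3\lambda^*/2)^d$.
Hence $\lambda^*\asymp\sqrt d$.
For nonzero $\lambda\in L$, the point $\lambda/(2\norm\lambda^2)$ has distance at least $1/(2\norm\lambda)$ from $L^*$.
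Therefore
\begin{equation}\label{eq:minL}
  \lambda_1(L)\ge\frac1{3\lambda^*}\ge\frac c{\sqrt d}
\end{equation}
for an absolute constant $c>0$.

\begin{lemma}\label{lem:smooth}
If each of $S$ and $S'$ is one of the shells \eqref{eq:shells} or the ball $B_{\sqrt d/4}$, then
\[
  \sum_{\lambda\in L}|S\cap(S'+\lambda)|\le(1+Q^{-1})\frac{|S||S'|}{\det L}.
\]
\end{lemma}

\begin{proof}
Parseval's identity on $\R^d/L$ gives
\begin{equation}\label{eq:parseval}
  \sum_{\lambda\in L}|S\cap(S'+\lambda)|
  =\frac1{\det L}\sum_{\xi\in L^*}\widehat{\1_S}(\xi)\overline{\widehat{\1_{S'}}(\xi)}.
\end{equation}
We bound the terms with $\xi\ne0$.

For $x\ge\lambda^*$, the Voronoi cells of the points of $L^*\cap B_x$ lie in $B_{3x}$.
There are therefore at most $\kappa_d(3x)^d\det L$ such points.
For $\sqrt d/4\le\rho\le2\sqrt d$, we have $2\pi\rho\lambda^*\ge1$ and
\[
  \widehat{\1_{B_\rho}}(\xi)=(\rho/\norm\xi)^{d/2}J_{d/2}(2\pi\rho\norm\xi).
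\]
Group the nonzero dual vectors according to $2^i\lambda^*\le\norm\xi<2^{i+1}\lambda^*$, and apply Theorem~\ref{thm:Landau}.
This yields
\[
  \sum_{\xi\in L^*\setminus\{0\}}|\widehat{\1_{B_\rho}}(\xi)|^2
  \le6^d\kappa_d\rho^d\det L\sum_{i\ge0}2^{-2i/3}
  \le3\cdot12^dV\det L.
\]
The indicator of a shell is a difference of two such indicators.
By Cauchy--Schwarz, the nonzero frequencies contribute at most $12^{d+1}V\le13^dV$ to \eqref{eq:parseval}.

Both $S$ and $S'$ have volume at least $4^{-d}V$.
Thus the term $\xi=0$ is at least $16^{-d}VQ^j$, by \eqref{eq:detL}.
The relative error is at most $208^dQ^{-j}\le208^de^{-7(d-2)}\le Q^{-1}$.
\end{proof}

Put $\phi_{st}(\lambda)\coloneqq|S_s\cap(S_t+\lambda)|$.
The next lemma shows that this weight is spread over many vectors.

\begin{lemma}\label{lem:energy}
We have $\#(L\cap B_{3\sqrt d})\le Q^{O(1)}$, and, for all $s$ and $t$,
\[
  \sum_{\lambda\in L}\phi_{st}(\lambda)^2\le Q^{-9}\frac{V^3}{\det L}.
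\]
\end{lemma}

\begin{proof}
If $\norm\lambda\le\sqrt d/4$, then $B_{\sqrt d/4}\cap(B_{\sqrt d/4}+\lambda)$ contains a ball of radius $\sqrt d/8$.
Lemma~\ref{lem:smooth} therefore gives
\begin{equation}\label{eq:short}
  \#(L\cap B_{\sqrt d/4})\le2^{1-d}\frac V{\det L}.
\end{equation}
By taking differences, the same bound holds for the number of lattice points in any ball of radius $\sqrt d/8$.
Since $2^{O(d)}$ such balls cover $B_{3\sqrt d}$, the first assertion follows.

If $\norm\lambda>\sqrt d/4$, then $S_s\cap(S_t+\lambda)$ lies in a ball of squared radius $(e^{2\varepsilon}-1/64)d\le0.99d$.
Thus $\phi_{st}(\lambda)\le e^{-d/200}V$.
For the remaining vectors, use $\phi_{st}\le VQ^{1/5}$ and \eqref{eq:short}.
Together with Lemma~\ref{lem:smooth} and \eqref{eq:shell-volume}, this gives
\[
  \sum_{\lambda\in L}\phi_{st}(\lambda)^2\le\bigl(2^{1-d}+2e^{-d/200}\bigr)Q^{2/5}\frac{V^3}{\det L}.
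\]
Finally, $e^{-d/200}\le Q^{-10}$.
\end{proof}

\subsection{Choosing the labels}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
All the functions $\phi_{st}$ vanish outside $B_{3\sqrt d}$.
List the set $X\coloneqq(L\cap B_{3\sqrt d})\setminus\{0\}$ using Theorem~\ref{thm:MV} and Lemma~\ref{lem:energy}.
By \eqref{eq:minL}, $\lambda_1(QL)>6\sqrt d$.
Hence $X$ maps injectively to the nonzero elements of $L/QL\cong\F_Q^d$.

Each value $\phi_{st}(\lambda)$ is a signed sum of four volumes of intersections of two balls.
These are one-dimensional integrals, and Riemann sums approximate them to any prescribed inverse-polynomial accuracy in time $Q^{O(1)}$.
We can therefore compute rational weights $w_{st}\ge\phi_{st}$ on $X$ such that
\[
  \sum_Xw_{st}\le(1+2Q^{-1})\frac{|S_s||S_t|}{\det L}
  \quad\text{and}\quad
  \sum_Xw_{st}^2\le2Q^{-9}\frac{V^3}{\det L}.
\]

Apply Lemma~\ref{lem:hash} to these $\nu^2$ weights, with $q=Q$, $a=j+1$, and $Y=\{0\}^j\times\F_Q$.
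Regard the resulting map $h$ as a surjection from $L$.
Let $\Delta\coloneqq h^{-1}(Y)$, and let $\chi$ be the last coordinate of $h$.
Then $D=Q^j\det L$ lies in the stated range, and \eqref{eq:shell-volume} implies \eqref{eq:window}.

The left side of \eqref{eq:regular} is at most
\[
  (1+2Q^{-1})\frac{|S_s||S_t|}{QD}+\Bigl(4\nu^2Q^2\,Q^{-9}\frac{V^3}{QD}\Bigr)^{1/2}.
\]
The square root is at most $VQ^{-3}$, whereas $|S_s||S_t|/(QD)\ge VQ^{-1}$.
This proves \eqref{eq:regular}.
\end{proof}

\section{The lattice and its covering multiplicity}\label{sec:lattice}

Let $A\ge50$ be an absolute integer constant, to be fixed in Lemma~\ref{lem:typical}.
For large $n$, let $Q$ be the least prime that is at least $n^A$, and put
\[
  b\coloneqq\lceil K\log Q\rceil,\qquad r\coloneqq\lfloor n/b\rfloor,\qquad k\coloneqq\lfloor r/2\rfloor.
\]
Write $n=d_1+\cdots+d_r$ with $d_i\in\{b,b+1\}$.
Let $\Lambda_n$ be the concatenation of the blocks supplied by Proposition~\ref{prop:block} in these dimensions.
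Since $Q\le2n^A$, the prime and the blocks can be found in polynomial time.
A basis of $\Lambda_n$ is then obtained by linear algebra over $\F_Q$ and a Hermite normal form computation.
Thus the sequence is explicit.

Stirling's formula gives $V_d=(2\pi e)^{d/2}e^{O(\log d)}$.
By \eqref{eq:det}, $\det\Lambda_n=(2\pi e)^{n/2}e^{O(r\log b)}$, and $r\log b=o(n)$.
Consequently,
\begin{equation}\label{eq:radius}
  R(\theta)=(1+o(1))\sqrt n\quad\text{uniformly for }n^{-3}\le\theta\le n^3.
\end{equation}

The ball is not a union of cells, but almost all of it is.

\begin{lemma}\label{lem:typical}
If $A$ is large enough, then, for all sufficiently large $n$ and $n^{-3}\le\theta\le n^3$, the union $U$ of the cells contained in $B_{R(\theta)}$ satisfies $|U|\ge(1-n^{-4})|B_{R(\theta)}|$.
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector in $\R^{n+2}$.
The first $n$ coordinates of $R(\theta)g/\norm g$ form a uniform point $z=(z_1,\ldots,z_r)$ of $B_{R(\theta)}$.
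By \eqref{eq:radius} and the Chernoff bound for chi-squared variables,
\[
  \Prb\bigl[\norm{z_i}\notin(e^{-\varepsilon}\sqrt{d_i},e^{\varepsilon}\sqrt{d_i}\,]\bigr]\le4e^{-c\varepsilon^2b}
\]
with an absolute constant $c>0$.
Since $b\ge KA\log n$, we can fix $A$ so that this is at most $n^{-6}$.

Outside these $r$ events, $z$ lies in a cell.
Consecutive radii in \eqref{eq:shells} have ratio $e^{2\varepsilon/\nu}$, so this cell is contained in $B_{R(\theta)}$ whenever $\norm z\le e^{-2\varepsilon/\nu}R(\theta)$.
As $\nu\ge n^5$, the total exceptional probability is at most $rn^{-6}+2\varepsilon n/\nu\le n^{-4}$.
\end{proof}

\begin{proposition}\label{prop:moment}
For all sufficiently large $n$ and $n^{-3}\le\theta\le n^3$,
\begin{equation}\label{eq:covered}
  1-u_{\Lambda_n}(\theta)\ge(1-2n^{-4})\frac\theta{1+\theta}.
\end{equation}
For every fixed $\theta>0$,
\begin{equation}\label{eq:subpoisson}
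  \Prb[N_\theta\ge2]\le\theta^2+o(1)
  \quad\text{and}\quad
  \E|N_\theta-\theta|\le\sqrt\theta+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Take $U$ from Lemma~\ref{lem:typical}, and put $\theta'\coloneqq\E N_U$.
Then $N_U\le N_\theta$ and $(1-n^{-4})\theta\le\theta'\le\theta$.
Since $Q\ge n^{50}$, Proposition~\ref{prop:concat} gives $\E N_U^2\le(1+n^{-4})(\theta'+\theta'^2)$.
The Cauchy--Schwarz inequality $\Prb[N_U>0]\ge\theta'^2/\E N_U^2$ now proves \eqref{eq:covered}.

The first estimate in \eqref{eq:subpoisson} follows from $\Prb[N_\theta\ge2]\le\E N_\theta-\Prb[N_\theta\ge1]$.
The second follows from $\E|N_\theta-\theta|\le2(\theta-\theta')+(\operatorname{Var}N_U)^{1/2}$.
\end{proof}

\section{From second moments to exponential decay}\label{sec:exp}

The argument in this section uses only \eqref{eq:subpoisson} and the geometry of the Euclidean ball.

\begin{proposition}\label{prop:exp}
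Suppose that lattices $\Lambda_n\subseteq\R^n$ satisfy \eqref{eq:subpoisson} for every fixed $\theta>0$.
Then $u_{\Lambda_n}(\theta)\le e^{-\theta}+o(1)$ for every fixed $\theta>0$.
\end{proposition}

\begin{proof}
We first describe a Gaussian perturbation of the target.
We then use it twice: to exclude acute angles between the nearest lattice points, and to bound the probability of a hole.

\emph{The perturbation.}
Let $y$ be uniform on $\R^n/\Lambda_n$, and call the elements of $y-\Lambda_n$ \emph{residuals}.
Put $R\coloneqq R(1)$, and define the \emph{level} of a nonzero vector $z$ by $\ell(z)\coloneqq n\log(\norm z/R)$.
Thus $N_\theta$ counts the residuals of level at most $\log\theta$.
By \eqref{eq:unfold}, their levels have intensity $e^x\dd x$.

Fix $T>0$.
Let $g$ be an independent standard Gaussian vector, and put $\sigma\coloneqq\sqrt T R/n$.
The point $y+\sigma g$ is again uniform, and its residuals are the vectors $z+\sigma g$.
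Given $y$, the variables $\xi_z\coloneqq\langle z,g\rangle/\norm z$ are standard Gaussians whose correlations are the cosines between the residuals.
The inequality $\log(1+x)\le x$ gives
\[
  \ell(z+\sigma g)\le\ell(z)+\frac R{\norm z}\sqrt T\,\xi_z+\frac{R^2}{\norm z^2}\,\frac{\norm g^2}n\,\frac T2.
\]
Fix also $x_0>0$, $\tau\in\R$, and $\eta>0$.
On the event $\norm g^2\le n+n^{2/3}$, which has probability $1-o(1)$, and for large $n$, every residual with $|\ell(z)|\le x_0$ satisfies
\begin{equation}\label{eq:move}
  \ell(z)+\frac T2+\sqrt T\,\xi_z\le\tau
  \quad\Longrightarrow\quad
  \ell(z+\sigma g)\le\tau+\eta.
\end{equation}

\emph{No acute pairs.}
Fix $x_0>0$ and $0<\delta<1$.
Let $\beta$ be the upper limit of the probability that two distinct residuals with levels in $[-x_0,x_0]$ have cosine at least $\delta$.
For such a pair, Theorem~\ref{thm:Slepian} and integration of the bivariate Gaussian density over a unit square give
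\[
  \Prb_g[\xi_z\le-\sqrt T\text{ and }\xi_{z'}\le-\sqrt T]\ge\exp\Bigl(-\frac T{1+\delta}-O_\delta(\sqrt T)\Bigr)\quad\text{for }T\ge1.
\]
Apply \eqref{eq:move} with $\tau=x_0-T/2$ and $\eta=1$.
The first estimate in \eqref{eq:subpoisson}, at the perturbed target, yields
\[
  \beta\exp\Bigl(-\frac T{1+\delta}-O_\delta(\sqrt T)\Bigr)\le e^{2x_0+2-T}.
\]
Letting $T\to\infty$ shows that $\beta=0$.

\emph{The hole probability.}
Now fix arbitrary $T$, $\tau$, and $\eta$.
Let $p(x)\coloneqq\Phi\bigl((\tau-x-T/2)/\sqrt T\bigr)$, and define sums over residuals by
\[
  W\coloneqq\sum_zp(\ell(z))
  \quad\text{and}\quad
  W_0\coloneqq\sum_{|\ell(z)|\le x_0}p(\ell(z)).
\]
For fixed $m$ and $\delta$, with probability at least $1-e^{x_0}/m-o(1)$, the second sum has at most $m$ terms and all the corresponding cosines are at most $\delta$.
Condition on such a $y$.
Compare $(-\xi_z)$, by Theorem~\ref{thm:Slepian}, with a Gaussian vector whose off-diagonal correlations all equal $\delta$.
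In dimension at most $m$, the latter is within total variation distance $\omega_m(\delta)$ of an independent vector, where $\omega_m(\delta)\to0$ as $\delta\to0$.
The probability that none of these residuals satisfies the premise of \eqref{eq:move} is therefore at most
\[
  \prod_{|\ell(z)|\le x_0}\bigl(1-p(\ell(z))\bigr)+\omega_m(\delta)\le e^{-W_0}+\omega_m(\delta).
\]
Also, $\E(W-W_0)=\int_{|x|>x_0}p(x)e^x\dd x$, which is independent of $n$ and tends to zero as $x_0\to\infty$.
Let $n\to\infty$, $\delta\to0$, $m\to\infty$, and $x_0\to\infty$, in this order.
We obtain
\begin{equation}\label{eq:hole}
  \limsup_nu_{\Lambda_n}(e^{\tau+\eta})\le\limsup_n\E e^{-W}\le\exp(-e^\tau)+\limsup_n\E|W-e^\tau|.
\end{equation}

Let $\xi$ be an independent standard Gaussian variable, and put $\Theta\coloneqq\exp(\tau-T/2-\sqrt T\,\xi)$.
Then $W=\E_\xi N_\Theta$ and $\E\Theta=e^\tau$.
Since $\E_y|N_\Theta-\Theta|\le2\Theta$, the reverse Fatou lemma and \eqref{eq:subpoisson} give
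\[
  \limsup_n\E|W-e^\tau|\le\E\sqrt\Theta=e^{\tau/2-T/8}.
\]
Take $\tau=\log\theta-\eta$ in \eqref{eq:hole}, and let $T\to\infty$ and then $\eta\to0$.
\end{proof}

\section{Proofs of the lattice theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~(ii) follows from Propositions~\ref{prop:moment} and~\ref{prop:exp}.
For $n^{-3}\le\theta\le n^3$, part~(i) follows from \eqref{eq:covered}.
For larger $\theta$, use that $1-u_{\Lambda_n}(\theta)$ is nondecreasing.
For smaller $\theta$, use that $(1-u_{\Lambda_n}(\theta))/\theta$ is nonincreasing, by \eqref{eq:voronoi} and the convexity of $\cV$.
In both cases it remains only to note that $(1-2n^{-4})/(1+n^{-3})\ge1-n^{-2}$.
\end{proof}

Part~(i) shows that the image of $B_{R(2)}$ occupies more than half of the torus, so it meets each of its translates.
Therefore
\begin{equation}\label{eq:crude}
  \covrad(\Lambda_n)\le2R(2)\le3R(1).
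\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Write $u\coloneqq u_{\Lambda_n}$.
Integrating the tail of $\dist(y,\Lambda_n)^2$ gives
\[
  n\kappa_n^{2/n}G(\Lambda_n)=\frac{\E\dist(y,\Lambda_n)^2}{R(1)^2}
  =1+\frac2n\int_{\R}\bigl(u(e^x)-\1_{\{x<0\}}\bigr)e^{2x/n}\dd x.
\]
For $x<0$, the integrand has absolute value at most $e^x$, by \eqref{eq:voronoi}.
For $x\ge0$, Theorem~\ref{thm:main}(i) and the first inequality in \eqref{eq:crude} give
\[
  u(e^x)\le\min\{u(e^x),e^{-x}\}+n^{-2}\1_{\{x\le n\}}.
\]
The last term contributes $O(1/n)$ to the integral.
The reverse Fatou lemma and Theorem~\ref{thm:main}(ii) now show that the integral is at most
\[
  \int_{\R}\bigl(\exp(-e^x)-\1_{\{x<0\}}\bigr)\dd x+o(1)=\Gamma'(1)+o(1).
\]
Since $\Gamma(1+2/n)=1+2\Gamma'(1)/n+O(n^{-2})$, the first assertion follows.

For the second, let $\varrho$ be the norm of a centered Gaussian vector in $\R^{n+2}$ with covariance $\sigma^2I$.
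Given $\varrho$, its first $n$ coordinates are uniform on $B_\varrho$.
With $\Theta\coloneqq(\varrho/R(1))^n$, equation \eqref{eq:voronoi} gives
\[
  \gamma_\sigma(B_{R(1)})-\gamma_\sigma(\cV)
  =\E\Bigl[\min\{1,\Theta^{-1}\}-\frac{1-u(\Theta)}\Theta\Bigr]
  \le n^{-2}+\E\min\{\Theta,\Theta^{-1}\}.
\]
Up to an additive constant, $\log\Theta$ is $n/2$ times the logarithm of a chi-squared variable with $n+2$ degrees of freedom.
By Stirling's formula, its density is $O(n^{-1/2})$.
The last expectation is therefore $O(n^{-1/2})$, uniformly in $\sigma$.
\end{proof}

The final step is Davenport's diagonal gluing~\cite{Davenport}, which turns a bound on the mean squared distance into a bound on the covering radius.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Put $m\coloneqq\lfloor\sqrt n\rfloor$ and $t\coloneqq n-m^2\le2m$.
Let $R$ be the radius $R(1)$ of the lattice $\Lambda_m$, so that $R=(1+o(1))\sqrt m$ by \eqref{eq:radius}.
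Since $\Gamma'(1)<0$, the preceding proof gives $\E\dist(x,\Lambda_m)^2\le R^2$ for uniform $x$ and large $m$.
Define the explicit lattice
\[
  \Lambda'\coloneqq\Bigl(\Lambda_m^{\oplus m}+\{(x,\ldots,x)\colon x\in n^{-1}\Lambda_m\}\Bigr)\oplus n^{-1}\Z^t\subseteq\R^n.
\]
Its determinant is $n^{-m-t}(\kappa_mR^m)^m$.

Given $y_1,\ldots,y_m\in\R^m$, averaging produces an $x\in\R^m$ with $\sum_i\dist(y_i-x,\Lambda_m)^2\le mR^2$.
By \eqref{eq:crude}, some point of $n^{-1}\Lambda_m$ lies within $3R/n$ of $x$.
Hence
\[
  \covrad(\Lambda')\le\sqrt m\,R\Bigl(1+\frac3n\Bigr)+\frac{\sqrt t}n\le\sqrt m\,R\Bigl(1+\frac4n\Bigr).
\]
The covering density is thus at most $e^4n^{m+t}R^t\,\kappa_nm^{n/2}/\kappa_m^m$.
By Stirling's formula and $m^2\le n$,
\[
  \frac{\kappa_nm^{n/2}}{\kappa_m^m}\le(2\pi e)^{t/2}\Bigl(\frac{m^2}n\Bigr)^{n/2}e^{O(m\log m)}\le e^{O(m\log m)}.
\]
The remaining factors are also $\exp(O(\sqrt n\log n))$.
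\end{proof}

\section{Binary linear codes}\label{sec:codes}

In Hamming space the ambient group itself serves as the auxiliary lattice, so no Fourier estimate is needed.
Constants in this section may depend on $p$, and $K$, $\varepsilon$, and $A$ are chosen anew.

\begin{proof}[Proof of Theorem~\ref{thm:codes}]
We construct regular blocks, concatenate them, and then express the decoding probability through the covered proportions.

\emph{The blocks.}
Let $Q=2^w$ lie in $[n^A,2n^A)$, where $A\ge50$.
Define $b$, $r$, $k$, and $d_i$ as in Section~\ref{sec:lattice}.
For $d\in\{b,b+1\}$, put $V\coloneqq2^{dH(p)}$.
Take as shells the Hamming spheres $S_s\subseteq\F_2^d$ with $|s-pd|\le\varepsilon d$, and again write $\phi_{st}(\lambda)\coloneqq|S_s\cap(S_t+\lambda)|$.
Then $\sum_\lambda\phi_{st}(\lambda)=|S_s||S_t|$.

There is a constant $c>0$, depending only on $p$, for which the following two statements hold whenever $\varepsilon$ is sufficiently small.
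First, at most $2^{dH(p/2)}\le e^{-cd}V$ vectors have weight at most $pd/2$.
Second, $\phi_{st}(\lambda)\le e^{-cd}|S_s|$ if $\lambda$ has weight $v>pd/2$.
Indeed, if $z\in S_s$ and $z+\lambda\in S_t$, then the supports of $z$ and $\lambda$ share $(v+s-t)/2\ge(1/2-2\varepsilon/p)v$ coordinates.
For uniform $z\in S_s$, the mean overlap is at most $(p+\varepsilon)v$, and Hoeffding's inequality for sampling without replacement applies.

Choose $K\ge10/c$ large enough that $dH(p)+w+4\le d$ for large $n$.
Next choose $\varepsilon$ small enough that \eqref{eq:shell-volume} holds.
This is possible because $\bigl|\log(|S_s|/V)\bigr|=O(\varepsilon d+\log d)$.
The two statements above then give
\[
  \sum_\lambda\phi_{st}(\lambda)^2\le2e^{-cd}Q^{3/5}V^3\le Q^{-9}V^3.
\]
Let $j$ be any integer with $|j-dH(p)+w/2|\le2$.
Apply Lemma~\ref{lem:hash} to the weights $\phi_{st}$ on $\F_2^d\setminus\{0\}$, with $q=2$, $a=j+w$, and $Y=\{0\}^j\times\F_2^w$.
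Let $\Delta\coloneqq h^{-1}(Y)$, and let $\chi$ consist of the last $w$ coordinates of $h$, identified additively with $\F_Q$.

Here $D=2^j$ is within a factor $4$ of $VQ^{-1/2}$, so \eqref{eq:window} holds.
The square-root term in Lemma~\ref{lem:hash} is at most $VQ^{-3}$, and $|S_s||S_t|/(QD)\ge VQ^{-1}$.
Thus the block is $Q$-regular.

\emph{The code.}
By \eqref{eq:det}, the concatenation has codimension $w(r-k)+\sum_ij_i$.
As the $j_i$ vary, their sum takes every integer value within $r$ of $nH(p)-rw/2$.
Since $r\asymp n/\log n$, we can make the codimension exactly $m$.

Let $|t-pn|\le n^{2/3}$, and let $U$ consist of the words of weight at most $t$ that lie in a cell.
This is a union of cells.
A uniform word of weight at most $t$ has weight $(p+o(1))n$ except with probability $\exp(-\Omega(n^{2/3}))$.
Given its weight, the weight of each block is hypergeometric.
If $A$ is large enough, Hoeffding's inequality therefore shows that $U$ contains a proportion at least $1-n^{-4}$ of the ball.
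Proposition~\ref{prop:concat} and Cauchy--Schwarz now prove~(i), exactly as in \eqref{eq:covered}.

\emph{Decoding.}
Put $a_t\coloneqq p^t(1-p)^{n-t}$ for $0\le t\le n$, and put $a_{n+1}\coloneqq0$.
Consider any code $C$ of size $2^{n-m}$, and let $f_C(t)$ be the proportion of words within distance $t$ of it.
Its probability of correct maximum-likelihood decoding is
\begin{equation}\label{eq:decode}
  \frac1{\#C}\sum_{y\in\F_2^n}a_{\dist(y,C)}=\sum_{t=0}^n\pi_t\frac{f_C(t)}{\theta_t},
  \quad\text{where}\quad
  \pi_t\coloneqq(a_t-a_{t+1})\sum_{i\le t}\binom ni.
\end{equation}
The numbers $\pi_t$ form the law of $T\coloneqq\min\{Z+Z',n\}$, where $Z$ is binomial with parameters $n$ and $p$, and $Z'\ge0$ is an independent geometric variable with ratio $p/(1-p)$.
Hence $\max_t\pi_t=O(n^{-1/2})$, and the indices with $|t-pn|>n^{2/3}$ have total mass $\exp(-\Omega(n^{1/3}))$.

On the remaining indices, $\theta_{t+1}/\theta_t\ge(n-t)/(t+1)$ is bounded away from $1$.
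Thus $\sum_t\min\{\theta_t,\theta_t^{-1}\}=O(1)$ over this range.
Every code satisfies $f_C(t)/\theta_t\le\min\{1,\theta_t^{-1}\}$.
By~(i), our code falls short of this bound by at most $n^{-2}+\min\{\theta_t,\theta_t^{-1}\}$.
Substitution in \eqref{eq:decode} proves~(ii).

The same estimates show that the error probability of our code is $\Prb[\theta_T>1]+O(n^{-1/2})$.
For $t=pn+O(\sqrt n)$, Stirling's formula gives
\[
  \log_2\theta_t=nH(p)+(t-pn)\log_2\frac{1-p}p-\frac12\log_2n-m+O(1).
\]
By the Berry--Esseen theorem, the distribution function of $(T-pn)/\sqrt{np(1-p)}$ differs from $\Phi$ by $O(n^{-1/2})$.
The error probability is therefore at most $\delta$ when $n-m$ is given by \eqref{eq:ppv} with a sufficiently large constant.
\end{proof}

\end{document}
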